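\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{The unrecognizability of the $4$-sphere and its GK-trisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm recognizes the $4$-sphere, up to either diffeomorphism or homeomorphism, even among manifolds given by GK-trisection diagrams of one fixed type. We also construct a $2$-knot whose group has unsolvable word problem, and prove that the unknotting problem for $2$-knots is undecidable.
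\end{abstract}

\maketitle

We show that it is undecidable whether a GK-trisection diagram, or a triangulation, describes $S^4$. The proof rests on one technical lemma, which forces arbitrarily many prescribed commutation relations to hold in the group of a $2$-sphere in $S^4$. Its main inputs are the twist- and roll-spun knots of Zeeman \cite{Zeeman} and Litherland \cite{Litherland}, and Carmichael's theorem on the prime factors of Fibonacci numbers \cite{Carmichael}.

Section 1 recalls the classification problem for trisections and what was known about recognizing spheres. Section 2 is devoted to the lemma. In Section 3 we use it to build a $2$-knot group with unsolvable word problem, deduce the main results, and point out some cases that remain open.

\section{GK-trisections and the recognition of spheres}

Manifolds are smooth, connected and oriented unless stated otherwise. In dimension $4$ the smooth and PL classifications agree, and we pass between the two freely. Our notation for trisections is that of Schirmer \cite{Schirmer}.

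\begin{definition}
A {\em $(g,k_1,k_2,k_3)$-trisection} of a closed $4$-manifold $X$ is a decomposition $X=V_1\cup V_2\cup V_3$ in which $V_i\cong\natural^{k_i}S^1\times D^3$, each $V_i\cap V_j$ with $i\neq j$ is a $3$-dimensional handlebody of genus $g$, and $\Sigma=V_1\cap V_2\cap V_3$ is the common boundary of these three handlebodies. Their union is the {\em tripod} of the trisection. A {\em diagram} consists of $\Sigma$ and a complete system of meridian curves for each of the three.
\end{definition}

Gay and Kirby \cite{Gay-Kirby} proved that every closed $4$-manifold has a trisection, and that the tripod, hence any diagram, determines the manifold. A stabilization raises $g$ and any chosen $k_i$ by one. Since $\chi(X)=2+g-k_1-k_2-k_3$, a trisection of a homology $4$-sphere has $g=k_1+k_2+k_3$.

A diagram is a finite combinatorial object, just like a Heegaard diagram. For Heegaard diagrams the most basic classification problem has a satisfactory solution.

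\begin{theorem}\cite{Rubinstein},\cite{Thompson}
There is an algorithm which decides whether a closed $3$-manifold is $S^3$.
\end{theorem}

The same is true in dimension $4$ for the simplest types of trisection. Meier and Zupan \cite{Meier-Zupan} classified the balanced trisections of genus two, and Schirmer \cite{Schirmer} classified the $(g,g-1,k,0)$-trisections. Meier, Schirmer and Zupan \cite{MSZ} extended this to all trisections with some $k_i\geq g-1$. In each of these families, homology detects $S^4$. Schirmer observes that, by Freedman's theorem, the tripods of manifolds homeomorphic to $S^4$ are the simply connected ones with $g=k_1+k_2+k_3$. He proposes the problem of characterizing those which give the standard smooth sphere. One would hope for a characterization that can be checked.

\begin{question}\label{q:main}
Is there an algorithm which decides whether a trisection diagram describes $S^4$?
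\end{question}

This is a form of the old problem of recognizing the $4$-sphere. Markov \cite{Markov} showed in 1958 that some closed $4$-manifold cannot be recognized; see also \cite{BHP}. S.~P.~Novikov showed that $S^n$ cannot be recognized when $n\geq 5$; see \cite{VKF}. Markov's method applies to $\#^nS^2\times S^2$ for large $n$, and the value of $n$ was lowered to $14$ by Shtan'ko \cite{Shtanko}, to $12$ by Gordon \cite{Gordon}, and to $9$ by Tancer \cite{Tancer}. Uncomputable invariants of trisections are studied in \cite{DKLR}. As far as we know, the case of $S^4$ has remained open in both the smooth and the topological category. Here is our answer.\\

\noindent{\bf Theorem \ref{thm:main}.} {\em There is an integer $k$ for which no algorithm decides whether a $(3k,k,k,k)$-trisection diagram of a homology $4$-sphere describes a manifold diffeomorphic to $S^4$. The same holds with ``homeomorphic'' in place of ``diffeomorphic.''}\\

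So neither of Schirmer's two classes of tripods has an effective characterization, even in a fixed genus. It follows that no closed smooth $4$-manifold at all can be recognized (Corollary \ref{cor:all}). Exotic $4$-spheres have recently been announced \cite{OpenAI}; our argument is independent of whether they exist.

The obstacle to Markov's method is that every relator in excess of the number of generators adds $2$ to the Euler characteristic, while the known presentations with unsolvable word problem have many excess relators. We avoid this cost by working with knotted spheres. We construct a smooth $2$-sphere in $S^4$ whose group has unsolvable word problem (Theorem \ref{thm:word}), which answers a question of Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS}. The same knot shows that the unknotting problem for $2$-spheres in $S^4$ is undecidable (Theorem \ref{thm:unknot}). For $n$-spheres in $S^{n+2}$ with $n\geq 3$, that result is due to Nabutovsky and Weinberger \cite{NW}.

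\section{A commutation lemma}

The goal of this section is Lemma \ref{lem:main}. We write $g^h=h^{-1}gh$ and $[g,h]=ghg^{-1}h^{-1}$. An automorphism {\em inverts} an element if it sends that element to its inverse. We use two standard facts about a closed $1$-manifold in a $4$-manifold: homotopic embeddings are isotopic, and surgery on a component, with either of its two framings, kills the normal closure of that component in $\pi_1$.

\begin{definition}
A {\em marked knot group} is a pair $(\Pi,m)$, where $\Pi$ is the group of a smooth $2$-sphere in the standard $S^4$ and $m$ is a meridian. Equivalently, $\Pi=\pi_1(M)$ for a closed $4$-manifold $M$ in which surgery on a loop representing $m$, suitably framed, gives $S^4$. The knot is the belt sphere of this surgery.
\end{definition}

\begin{lemma}\label{lem:fuse}
Let $(\Pi_1,m_1)$ and $(\Pi_2,m_2)$ be marked knot groups. Suppose that the retraction $\Pi_1*\Pi_2\to\Pi_2$ which kills $\Pi_1$ sends $\rho$ to a conjugate of $m_2$. Then $\big((\Pi_1*\Pi_2)/\nc{\rho},m_1\big)$ is a marked knot group.
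\end{lemma}

\begin{proof}
In $M_1\# M_2$ choose a loop in the first summand representing $m_1$, and a disjoint loop representing $\rho$. A suitable surgery on the first loop gives $S^4\# M_2$, and induces the retraction on fundamental groups. The second loop is now isotopic to one representing $m_2$, so a suitable surgery on it gives $S^4$. Performing the two surgeries in the opposite order proves the lemma.
\end{proof}

We need two special cases.

\begin{itemize}
\item[(A)] Suppose $\gamma\in\Pi_1$ generates a finite group $C$. Taking $\rho=m_2\gamma^{-1}$ shows that the amalgam of $\Pi_1$ with $\Pi_2/\nc{m_2^{|C|}}$ along $\gamma=m_2$ is a knot group marked by $m_1$. We call this {\em attaching along $\gamma$}.
\item[(B)] Suppose $c\in\Pi_2$. Taking $(\Pi_1,m_1)=(\Z,m)$ and $\rho=m_2c\,(c^m)^{-1}$ shows that $\langle \Pi_2,m\mid c^m=m_2c\rangle$ is a knot group marked by $m$.
\end{itemize}

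If $c^2=1$ in (B), then $(m_2c)^2=1$ in the new group. All of our relations will be consequences of one equation of this kind.

\begin{theorem}\cite{Zeeman},\cite{Litherland}\label{thm:spin}
Let $\pi$ be the group of a knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. For any integers $i,j$, the quotient of $\pi$ obtained by making $\mu^i\lambda^j$ central is a knot group marked by $\mu$. If $j=0$ and $i>0$, this quotient is $\pi_1(Y)\rtimes\langle\mu\rangle$, where $Y$ is the $i$-fold cyclic branched cover and $\mu$ acts as a generating covering transformation.
\end{theorem}

Three examples will be used. The $2$-twist spin of the $(2,N)$ torus knot, $N$ odd, has group
$$\langle z,t\mid z^N=1,\ z^t=z^{-1}\rangle,$$
marked by $t$. The $3$-twist spin of the trefoil has group $Q_8\rtimes\langle\mu\rangle$, where $\mu$ acts on the quaternion group $Q_8$ with order $3$.

The third example is the figure-eight knot with $(i,j)=(0,1)$. The figure-eight group is $F_2\rtimes\langle\mu\rangle$, and $\lambda$ is the commutator of a basis of the free group $F_2$. So we obtain the marked knot group
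$$\mathcal{R}=\Hh\rtimes\langle\mu\rangle,$$
where $\Hh$ is the free nilpotent group of rank $2$ and class $2$. Its commutator subgroup $\Hh'=\langle\lambda\rangle$ is central in $\mathcal R$. The quotient $\Hh/\Hh'$ is the Alexander module
$$\Oo=\Z[\alpha],\qquad \alpha=(3+\sqrt5)/2,$$
on which $\mu$ acts as multiplication by $\alpha$. Note that $\alpha-1$ is a unit of $\Oo$, and that Galois conjugation sends $\alpha$ to $\alpha^{-1}$.

For a prime $q\neq 2,5$, the ring $\Oo/q$ is either $\F_{q^2}$ or $\F_q\times\F_q$, and in the second case $\alpha$ has the form $(\beta,\beta^{-1})$. Hence the order of $\alpha$ modulo $q$ divides $q+1$ or $q-1$, and each $\alpha^i-1$ is zero or a unit in $\Oo/q$.

\begin{lemma}\label{lem:primes}
Let $n>12$ be odd and let $n'\in\{n,2n\}$. There is a prime $q\neq2,5$ modulo which $\alpha$ has order $n'$. It satisfies $q\geq n'-1$.
\end{lemma}

\begin{proof}
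Carmichael \cite{Carmichael} proved that for $i>12$ the $i$th Fibonacci number has a prime factor $q$ dividing no earlier one. In particular $q\neq 2,5$. The ratio of $(1+\sqrt5)/2$ to its conjugate is $-\alpha$, so Binet's formula shows that $-\alpha$ has order exactly $i$ modulo $q$. For $i=n$ this gives $\alpha$ order $2n$, and for $i=2n$ it gives $\alpha$ order $n$.
\end{proof}

\begin{lemma}\label{lem:gadget}
Let $C=\langle\gamma\rangle$ be a finite cyclic group. Then $\mathcal{R}/\nc{\mu^{|C|}}=P(C)\rtimes C$, where $\mu=\gamma$ and $P(C)$ is finite and nilpotent. Let $q$ be a prime not dividing $10|C|$, suppose that the order $n$ of $\alpha$ modulo $q$ divides $|C|$, and let $X$ be the Sylow $q$-subgroup of $P(C)$. Then there are nontrivial elements $x^+,x^-\in X$ and an involutive automorphism $\sigma$ of $X\rtimes C$ with the following properties.
\begin{enumerate}
\item The commutator subgroup $X'$ is cyclic, nontrivial, and centralized by $C$. The kernel of the action of $C$ on $X$ has index $n$.
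\item $\sigma$ preserves $X$, fixes $x^+$, and inverts $x^-$ and every element of $C$ and of $X'$.
\item An involution in $C$ which acts nontrivially on $X$ inverts $x^+$.
\item If $g,h\in C$ have odd order and act nontrivially on $X$, and $x$ is $x^+$ or its square, then $\langle g,h^x\rangle$ contains $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $P(C)$ is the largest quotient of $\Hh$ on which $\mu^{|C|}$ acts trivially. It is nilpotent with finite abelianization $\Oo/(\alpha^{|C|}-1)$, so it is finite. It is the direct product of its Sylow subgroups, so $X$ is a quotient of $\Hh$.

For the moment let $X$ be any quotient of $\Hh$ of odd order by a $\mu$-invariant subgroup. Then $X'$ is central and is generated by the image $e$ of $\lambda$, which $\mu$ fixes. Following Baer \cite{Baer}, put $g+h=gh[g,h]^{-1/2}$. This makes $X$ an abelian group in which $-g=g^{-1}$. The commutator is biadditive, the map $X\to X/X'$ is additive, and $gh=g+h+\frac12[g,h]$. The additive endomorphism $\mu-1$ vanishes on $X'$ and is invertible on $X/X'$. Therefore
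\begin{equation}\label{eq:split}
X=V\oplus X',\qquad V=(\mu-1)X\cong X/X'.
\end{equation}

Apply this first to the nonabelian group $\Hh/\Hh^q$ of order $q^3$. Here $V=\Oo/q$, so $\mu^n$ acts trivially, and $\Hh/\Hh^q$ is a quotient of $P(C)$. Thus the Sylow subgroup $X$ of the statement is nonabelian.

For that subgroup, $V=\Oo/I$ with $I=(\alpha^{|C|}-1,q^i)$ for large $i$, and the Frattini quotient of $X$ is $V/qV=\Oo/q$. An automorphism of $V$ of order prime to $q$ which is trivial on $V/qV$ is trivial. This proves (1). An involution acting nontrivially acts on $\Oo/q$ as $-1$, and hence on $V$ as $-1$. So (3) holds for any $x^+\in V$.

The ideal $I$ is invariant under Galois conjugation. Define $\sigma$ to be conjugation on $V$ and $-1$ on $X'$. The commutator of two elements of $V$ is $e$ raised to the determinant of their lifts to $\Oo\cong\Z^2$, and conjugation has determinant $-1$. So $\sigma$ respects the commutator as well as addition, and is an automorphism of the group $X$. It satisfies $\sigma\mu\sigma=\mu^{-1}$, so it extends to $X\rtimes C$, inverting $C$. Take $x^+=1\in V$ and $x^-=\alpha-\alpha^{-1}=\sqrt5\in V$. This proves (2).

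In (4), the elements $g$ and $h$ act on $\Oo/q$ as powers $\beta,\beta'\neq1$ of $\alpha$ of odd order. The commutator $[g,h^x]$ lies in $X$, and its image in $\Oo/q$ is a unit multiple of $(\beta-1)(\beta'-1)$, hence a unit. Also $\beta\notin\F_q$, because $\beta$ differs from its conjugate $\beta^{-1}$. So $[g,h^x]$ and $[g,h^x]^g$ span the Frattini quotient, and therefore generate $X$.
\end{proof}

\begin{definition}
Let $\Yy$ be a set of letters. For a word $u$ in these letters, let $\bar u$ be the word obtained by replacing each letter by its inverse, without changing the order of the letters. Put $\kappa(u)=\bar u\,u^{-1}$.
\end{definition}

The first part of the next lemma imposes relations on a knot group. The second part is a tool for proving that a word is nontrivial there. A {\em $D$-group} is a group on which $D$ acts by automorphisms.

\begin{lemma}\label{lem:main}
Let $\Yy$ be a finite set of letters, let $U_y$ be a finite set of words in $\Yy$ for each $y\in\Yy$, and let $B$ be an integer. Then there exist
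\begin{itemize}
\item a marked knot group $(\Pi,m)$ containing, for each letter $y$, an element of finite odd order which we also call $y$;
\item a finite dihedral group $D=C\rtimes\langle\tau\rangle$;
\item for each letter $y$, a $D$-group $L_y$ containing an element, again called $y$, which has odd order greater than $B$, is fixed by $C$, and is inverted by $\tau$;
\end{itemize}
such that the following hold.
\begin{enumerate}
\item In $\Pi$, the element $y$ commutes with $\kappa(u)$ for every $u\in U_y$.
\item Let $\Lambda$ be a $D$-group containing every $L_y$ as a $D$-subgroup. Suppose that, in $\Lambda$, the element $\kappa(u)$ centralizes $L_y$ whenever $u\in U_y$. Then every word in $\Yy$ which is trivial in $\Pi$ is trivial in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may add the empty word to each $U_y$. To each pair $(y,u)$ with $u\in U_y$ we assign two {\em indices}, a first and a second. Let $J_y$ be the set of indices assigned to pairs with letter $y$, and number all the indices $1,\dots,J$.

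{\em Step 1: primes.} We treat the letters one after another. For each $j\in J_y$ in turn, choose a prime $p_j$ greater than $12$, than $B$, and than every prime chosen so far. Then use Lemma \ref{lem:primes} to choose a prime $q_j$ modulo which $\alpha$ has order $2p_j$. When $J_y$ is exhausted, choose a prime $\ell_y$ modulo which $\alpha$ has order $\prod_{j\in J_y}q_j$. Since $|J_y|\geq2$, the bound in Lemma \ref{lem:primes} shows that the primes are chosen in increasing order. In particular they are distinct. Put $N=3p_1\cdots p_J$.

{\em Step 2: the knot group.} Start with the marked knot group $Z\rtimes\langle t\rangle$, where $Z=\langle z\rangle$ has order $N$ and $z^t=z^{-1}$. Put $z_j=z^{N/p_j}$. Attach the group of the $3$-twist spun trefoil along $z$. Since $3$ divides $N$, this amalgamates $Q_8\rtimes Z$ along $Z$. Let $c$ be the central involution of $Q_8$. Then
$$C=Z\times\langle c\rangle$$
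is cyclic of order $2N$.

For each letter $y$ we make two further attachments. First attach a copy of $\mathcal{R}$ along a generator of $C$, which amalgamates a copy of $P(C)\rtimes C$. For $j\in J_y$ let $X_j$ be the Sylow $q_j$-subgroup of this copy of $P(C)$. Let $x_j\in X_j$ be the element $x^+$ of Lemma \ref{lem:gadget}, and let $e_j$ generate $X_j'$. By that lemma:
\begin{equation}\label{eq:first}
\begin{gathered}
\text{$z_j$ acts nontrivially on $X_j$, \quad $z_i$ centralizes $X_j$ for $i\neq j$,}\\
x_j^c=x_j^{-1}.
\end{gathered}
\end{equation}
The $e_j$ with $j\in J_y$ commute with each other and with $C$, and they are nontrivial. Their orders are prime to each other and to $|C|$. So
$$E_y=\prod_{j\in J_y}\langle e_j\rangle\qquad\text{and}\qquad C_y=C\times E_y$$
are cyclic. Now attach another copy of $\mathcal R$ along a generator of $C_y$, which amalgamates $P(C_y)\rtimes C_y$. Let $Y_y$ be the Sylow $\ell_y$-subgroup of $P(C_y)$. By Lemma \ref{lem:gadget}(1):
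\begin{equation}\label{eq:second}
\text{$C$ centralizes $Y_y$, \quad each $e_j$ with $j\in J_y$ acts nontrivially on $Y_y$.}
\end{equation}
We let the letter $y$ denote the element $x^-$ of $Y_y$, and we write $\hat y$ for the element $x^+$ of $Y_y$. The order of $y$ is a nontrivial power of $\ell_y$.

Let $\Pi_0$ be the result of all these attachments. By (A), it is a knot group marked by $t$. If $j$ and $j'$ are the first and second indices of $(y,u)$, put
$$g_j=u,\qquad g_{j'}=\hat y\,u,$$
reading $u$ in $\Pi_0$. By \eqref{eq:second}, each of $g_1,\dots,g_J$ centralizes $C$. Define
$$r_j=x_j^{\,g_j},\qquad v=r_Jr_{J-1}\cdots r_1,\qquad t_1=t^v.$$
By \eqref{eq:first},
\begin{equation}\label{eq:r}
r_j \text{ commutes with } z_i \text{ for } i\neq j,\qquad r_j^{\,c}=r_j^{-1}.
\end{equation}
Since $t_1$ is also a meridian, (B) shows that
$$\Pi=\langle \Pi_0,m\mid c^m=t_1c\rangle$$
is a knot group marked by $m$.

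{\em Step 3: proof of (1).} We work in $\Pi$, using the same names for the images of elements of $\Pi_0$. Let $\theta$ be the automorphism $g\mapsto g^{t_1}$. It inverts $z^v$. Since $(t_1c)^2=(c^m)^2=1$, we have $ct_1=t_1^{-1}c$, and so $\theta$ also inverts $z^{vc}$. Taking powers and using \eqref{eq:r}, we find that for every $j$ it inverts both
\begin{equation}\label{eq:two}
z_j^{\,v}=z_j^{\,r_jr_{j-1}\cdots r_1}\qquad\text{and}\qquad z_j^{\,vc}=z_j^{\,r_j^{-1}r_{j-1}^{-1}\cdots r_1^{-1}}.
\end{equation}

We claim that $\theta$ fixes $r_j$ and inverts $e_j^{\,g_j}$ for all $j$. Suppose inductively that it fixes $r_1,\dots,r_{j-1}$. By \eqref{eq:two} it inverts $z_j^{\,r_j}$ and $z_j^{\,r_j^{-1}}$. Consider the homomorphism
$$\psi\colon X_j\rtimes\langle z_j\rangle\to\Pi,\qquad \psi(h)=h^{g_j}.$$
As $g_j$ commutes with $z_j$, these two elements are the images of $z_j^{\,x_j}$ and $z_j^{\,x_j^{-1}}$. The automorphism $\sigma$ of Lemma \ref{lem:gadget} inverts $z_j^{\,x_j}$ and $z_j^{\,x_j^{-1}}$, so $\theta\psi$ and $\psi\sigma$ agree on them. They generate $X_j\rtimes\langle z_j\rangle$: conjugate both by $x_j$ and apply Lemma \ref{lem:gadget}(4) with $x=x_j^2$. Hence $\theta\psi=\psi\sigma$. Evaluating at $x_j$ and at $e_j$ proves the claim.

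Now let $j,j'$ be the two indices of $(y,u)$, and consider
$$\psi\colon Y_y\rtimes C_y\to\Pi,\qquad \psi(h)=h^u.$$
By the claim, $\theta$ inverts $\psi(e_j)$ and $\psi(e_{j'}^{\,\hat y})$. The automorphism $\sigma$ of $Y_y\rtimes C_y$ inverts $e_j$ and $e_{j'}^{\,\hat y}$, so $\theta\psi$ and $\psi\sigma$ agree on the subgroup these generate. By \eqref{eq:second} and Lemma \ref{lem:gadget}(4), that subgroup contains $Y_y$. Evaluating at $y$ gives
\begin{equation}\label{eq:key}
\theta(y^u)=(y^{-1})^u\qquad\text{for all } u\in U_y.
\end{equation}
Taking $u$ empty, we see that $\theta$ inverts every letter. So $\theta(u)=\bar u$ for every word $u$, and \eqref{eq:key} becomes $y^{\bar u}=y^u$. This says that $\kappa(u)$ commutes with $y$.

{\em Step 4: proof of (2).} Let $D=C\rtimes\langle\tau\rangle$, where $\tau$ is an involution inverting $C$, and put
$$L_y=\Big(\prod_{j\in J_y}X_j\Big)*_{E_y}(Y_y\rtimes E_y).$$
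Let $C$ act on the first factor as it does in $P(C)\rtimes C$, and trivially on the second. Let $\tau$ act by the automorphisms $\sigma$ on each $X_j$ and on $Y_y\rtimes E_y$. On $E_y$ the two prescriptions agree, since in both $C$ acts trivially and $\tau$ acts by inversion. So $L_y$ is a $D$-group, and its element $y$ has the stated properties.

Given $\Lambda$ as in (2), form the amalgam
$$\Omega_0=(\Lambda\rtimes D)*_C(Q_8\rtimes Z).$$
We define a homomorphism $\Pi_0\to\Omega_0$ on the pieces from which $\Pi_0$ was amalgamated. Map $Z\rtimes\langle t\rangle$ to $D$ by $z\mapsto z$ and $t\mapsto\tau$, and map $Q_8\rtimes Z$ by the identity. For each letter $y$, kill the unused Sylow subgroups to obtain maps
$$P(C)\rtimes C\to\Big(\prod_{j\in J_y}X_j\Big)\rtimes C,\qquad P(C_y)\rtimes C_y\to(Y_y\rtimes E_y)\times C,$$
whose targets lie in $L_y\rtimes C$. These maps agree on the amalgamated subgroups $Z$, $C$ and $C_y$.

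Let $j$ be an index of $(y,u)$. The image of $r_j$ is $\eta^u$, where $\eta$ is $x_j$ or $x_j^{\,\hat y}$. In either case $\eta$ lies in $L_y$ and is fixed by $\tau$. Since $\tau$ inverts every letter and $\kappa(u)$ centralizes $L_y$,
$$(\eta^u)^\tau=\eta^{\bar u}=\eta^{\kappa(u)u}=\eta^u.$$
So the image of $v$ commutes with $\tau$, and $t_1$ maps to $\tau$. Both $c$ and $\tau c$ have order $2$ in $D$. Hence $\Omega=\langle\Omega_0,m\mid c^m=\tau c\rangle$ is an HNN extension, and it contains $\Lambda$. Our homomorphism extends to $\Pi\to\Omega$ and sends each letter of $\Pi$ to the same letter of $\Lambda$. This proves (2).
\end{proof}

\section{The unrecognizability of $(3k,k,k,k)$-trisections of $S^4$}

Fix a finitely presented group $G$ with unsolvable word problem, and generators $g_1,\dots,g_n$ for it. Such groups exist by the Novikov--Boone theorem; see \cite[Chapter IV]{Lyndon-Schupp}. Throughout this section $w$ denotes a word in the $g_i$.

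\begin{theorem}\label{thm:word}
There is a smooth $2$-sphere in $S^4$ whose group $\Pi$ has unsolvable word problem. More precisely, from $w$ one can compute a commutator $\omega\in\Pi$ such that $\omega=1$ if and only if $w=1$ in $G$.
\end{theorem}

\begin{proof}
Let $G^*$ be a second copy of $G$, with generators $g_i^*$, and put
$$\widehat G=\langle G,G^*,h_0,h_1,\dots,h_n\mid h_i^{-1}g_i^{-1}h_i=g_i^*\ \ (1\leq i\leq n)\rangle.$$
This is the free product of $\langle h_0\rangle$ with a multiple HNN extension of $G*G^*$. So $G$ embeds in $\widehat G$, and no nontrivial element of $G$ commutes with $h_0$. There is an automorphism of $\widehat G$ which exchanges $g_i$ with $g_i^*$ and inverts every $h_i$. It also inverts $h_i^{-1}g_i$. The $d=2n+1$ elements $h_0$, $h_i$, $h_i^{-1}g_i$ generate $\widehat G$.

Thus $\widehat G=F/\Nn$, where $F$ is free on $f_1,\dots,f_d$ and $f_1$ maps to $h_0$. The subgroup $\Nn$ is the normal closure of finitely many relators $R$, and it is invariant under the automorphism $\iota$ of $F$ that inverts each $f_i$. Rewriting $w$ as an element of $F$, we have
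\begin{equation}\label{eq:dich}
[w,f_1]\in[\Nn,F]\ \text{ if } w=1\text{ in }G,\qquad [w,f_1]\notin\Nn\ \text{ otherwise.}
\end{equation}
Consider the $\iota$-invariant subgroup
$$\Delta=\{(f,f')\in F\times F: f\Nn=f'\Nn\},$$
and let $\Delta_0\leq \Delta$ be generated by the finitely many elements
\begin{equation}\label{eq:gens}
(f_i,f_i),\qquad (\iota(R)R^{-1},1),\qquad (\iota(R)f_iR^{-1},f_i).
\end{equation}
Multiplying the third on the left by the inverse of the second, and on the right by the inverse of the first, gives $([R,f_i],1)$. The elements $[R,f_i]$ normally generate $[\Nn,F]$ in $F$, and $\Delta_0$ contains the diagonal. Hence
\begin{equation}\label{eq:contain}
[\Nn,F]\times1\leq\Delta_0.
\end{equation}

Take five letters $a_1,a_2,b_1,b_2,s$. Put $A_i=a_1^ia_2$ and $B_i=b_1^ib_2$ for $1\leq i\leq d$. For $f\in F$, let $f_a$ be the word obtained by substituting
$$\kappa(A_i)=a_1^{-i}a_2^{-2}a_1^{-i}$$
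for each $f_i$. Define $f_b$ in the same way from the $B_i$. Then $\overline{f_a}=\iota(f)_a$ and $\overline{f_b}=\iota(f)_b$. Apply Lemma \ref{lem:main} with $B=2d$ and
\begin{gather*}
U_{a_1}=U_{a_2}=\emptyset,\qquad U_{b_1}=U_{b_2}=\{a_1,a_2\},\\
U_s=\{A_iB_i,\ R_a,\ R_aA_iB_i\},
\end{gather*}
where $i$ runs from $1$ to $d$ and $R$ runs over the relators. In any group where the $a$'s commute with the $b$'s, the rule $(f,f')\mapsto f_af'_b$ is a homomorphism from $F\times F$. It carries the elements \eqref{eq:gens} to the elements $\kappa(u)$ with $u\in U_s$. Define
$$\omega=\big[\,[w,f_1]_a\,,\,s\,\big].$$

In $\Pi$, each $b_j$ commutes with $\kappa(a_i)=a_i^{-2}$, and hence with $a_i$, which has odd order. So the homomorphism $F\times F\to\Pi$ is defined, and $s$ centralizes the image of $\Delta_0$. By \eqref{eq:dich} and \eqref{eq:contain}, $\omega=1$ whenever $w=1$ in $G$.

For the converse we construct a $D$-group $\Lambda$. Let $S_a=\langle a_1\rangle*\langle a_2\rangle$, a subgroup of $L_{a_1}*L_{a_2}$, and define $S_b$ likewise. Put
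$$\Lambda_0=(L_{a_1}*L_{a_2})*_{S_a}\big(S_a\times(L_{b_1}*L_{b_2})\big).$$
This is a $D$-group containing $S_a\times S_b$. The map $f\mapsto f_a$ embeds $F$ in $S_a$. Indeed, in the image of a reduced word, consecutive syllables $a_2^{\pm2}$ are separated by a power of $a_1$ whose exponent is nonzero and at most $2d$ in absolute value. Similarly $F$ embeds in $S_b$. So $\Delta$ is a subgroup of $\Lambda_0$, on which $C$ acts trivially and $\tau$ acts as $\iota$. The $D$-group
$$\Lambda=\Lambda_0*_\Delta(\Delta\times L_s)$$
satisfies the hypothesis of Lemma \ref{lem:main}(2). If $w\neq1$ in $G$, then $[w,f_1]_a\notin\Delta$ by \eqref{eq:dich}. So $\omega$ is a reduced word of length four in this amalgam. It is nontrivial in $\Lambda$, and therefore in $\Pi$.
\end{proof}

Let $m$ be the meridian of this knot, and let $M$ be the result of surgery on the knot. Put
$$W=M\#(S^1\times S^3),\qquad \pi_1(W)=\Pi*\langle\xi\rangle.$$
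Fix $22$ nonzero integers $i_0,\dots,i_{10},j_0,\dots,j_{10}$ with distinct absolute values, such that $i_0+\dots+i_{10}=0$ and $j_0+\dots+j_{10}=1$. Define
\begin{align*}
\rho_1&=m\,\xi^{i_0}\,\omega\,\xi^{i_1}\,\omega^{-1}\,\xi^{i_2}\,\omega\cdots\omega\,\xi^{i_9}\,\omega^{-1}\,\xi^{i_{10}},\\
\rho_2&=\omega\,\xi^{j_0}\,\omega\,\xi^{j_1}\cdots\omega\,\xi^{j_{10}},
\end{align*}
where the ten exponents of $\omega$ in $\rho_1$ alternate in sign.

\begin{lemma}\label{lem:sc}
If $w=1$ in $G$, then $\rho_1=m$ and $\rho_2=\xi$. Otherwise $\Pi$ embeds in $\pi_1(W)/\nc{\rho_1,\rho_2}$.
\end{lemma}

\begin{proof}
The first statement follows from the choice of exponents. Suppose $\omega\neq1$. Then $\rho_1$ and $\rho_2$ are cyclically reduced words of length $22$ in the free product. A word of length at least $4$ has an interior syllable which is a power of $\xi$. Each power of $\xi$ occurs at most once as a syllable of the four cyclic words $\rho_1^{\pm1},\rho_2^{\pm1}$. So two elements of the symmetrized set of relators that begin with the same word of length at least $4$ are equal. Pieces therefore have length at most $3$, and the small cancellation condition $C'(1/6)$ over the free product holds. This implies that each free factor embeds in the quotient \cite[Section V.9]{Lyndon-Schupp}.
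\end{proof}

\begin{proposition}\label{prop:four}
From $w$ one can compute four triangulated homology $4$-spheres $X_w^1,\dots,X_w^4$. If $w=1$ in $G$, at least one of them is diffeomorphic to $S^4$. If $w\neq1$, none of them is simply connected.
\end{proposition}

\begin{proof}
The $X_w^i$ are the results of surgery on $W$ along disjoint loops representing $\rho_1$ and $\rho_2$, with the four choices of framing. Since $\omega$ is a commutator, the two loops form a basis of $H_1(W)$. Also $\chi(W)=-2$. So each $X_w^i$ has $H_1=0$ and $\chi=2$, and is a homology sphere.

If $w=1$, the pair of loops is isotopic to the evident pair representing $m$ and $\xi$, and one choice of framings gives $S^4\#S^4$. If $w\neq1$, Lemma \ref{lem:sc} shows that $\pi_1(X_w^i)$ contains $\Pi$.

The construction is effective in the usual way \cite{Markov},\cite{BHP}. Fix once and for all a triangulation of $W$, with edge loops representing generators of $\pi_1(W)$. Given $w$, subdivide and find disjoint simple edge loops in the two homotopy classes. Identify their regular neighborhoods with $S^1\times D^3$ by exhaustive search, and glue in copies of $D^2\times S^2$ with and without the Gluck twist.
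\end{proof}

The loops $\rho_1$ and $\rho_2$ become arbitrarily long as $w$ varies. The next lemma shows that their length does not affect the genus; compare the treatment of loop surgery in \cite{Aranda-Zupan}.

\begin{lemma}\label{lem:genus}
If $X$ has a trisection of genus $g$, then the result of surgery on any framed loop in $X$ has a trisection of genus $g+2$.
\end{lemma}

\begin{proof}
Call a link $L$ in a handlebody $H$ {\em primitive} if $H$ is a boundary connected sum of a handlebody and solid tori whose cores are the components of $L$. We use the correspondence between trisections and handle decompositions \cite{Gay-Kirby},\cite{MSZ}. A closed $4$-manifold has a genus $g$ trisection if and only if it has a handle decomposition of the following kind. The $0$- and $1$-handles form $V_1$, there is a genus $g$ Heegaard splitting $\partial V_1=H\cup_\Sigma H'$, and the attaching link $L$ of the $2$-handles is primitive in $H$.

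The map $\pi_1(\Sigma)\to\pi_1(X)$ is onto. Take a short arc $\delta\subset\Sigma$, and push one of its endpoints around a loop in $\Sigma$ representing the given class. This isotopy carries $\delta$ to an embedded arc $\delta'$ with the same endpoints, and $\delta\cup\delta'$ represents that class. Push the interior of $\delta$ slightly into $H$ and the interior of $\delta'$ slightly into $H'$. We obtain a knot $K\subset\partial V_1-L$ which is isotopic in $X$ to the given loop.

Add a neighborhood of the boundary parallel arc $K\cap H'$ to $H$. This stabilizes the splitting, and $L\cup K$ is primitive in the enlarged handlebody. The belt circle of the new $1$-handle is a meridian $K^*$ of $K$. Push $K^*$ into the complementary handlebody, and add a neighborhood of $K^*$ and of a short arc joining it to the Heegaard surface. This is a second stabilization, after which $L\cup K\cup K^*$ is primitive.

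Attaching additional $2$-handles along $K$, with any framing, and along $K^*$, with framing $0$, performs surgery on $K$. The two framings of the surgery correspond to the two parities of the framing of $K$ \cite[Chapter 5]{Gompf-Stipsicz}.
\end{proof}

\begin{theorem}\label{thm:main}
There is an integer $k$ for which no algorithm decides whether a $(3k,k,k,k)$-trisection diagram of a homology $4$-sphere describes a manifold diffeomorphic to $S^4$. The same holds with ``homeomorphic'' in place of ``diffeomorphic.''
\end{theorem}

\begin{proof}
Choose $k$ so that $W$ has a trisection of genus $k-4$. By Lemma \ref{lem:genus}, each $X_w^i$ has a trisection of genus $k$. Its parameters satisfy $k_1+k_2+k_3=k$, so it stabilizes to a $(3k,k,k,k)$-trisection.

A diagram of such a trisection can be found by search. The $(3k,k,k,k)$-trisection diagrams can be enumerated, and each can be converted to a triangulation. Two triangulations of the same PL manifold are related by finitely many Pachner moves \cite{Pachner}. So we run through all diagrams and all sequences of moves until the given triangulation of $X_w^i$ appears.

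By Proposition \ref{prop:four}, $w=1$ in $G$ if and only if one of the four diagrams describes a manifold diffeomorphic to $S^4$. This happens if and only if one of them describes a manifold homeomorphic to $S^4$. An algorithm for either problem would solve the word problem in $G$.
\end{proof}

\begin{corollary}\label{cor:all}
Let $X$ be any closed smooth $4$-manifold, orientable or not. No algorithm decides whether a triangulated $4$-manifold is diffeomorphic to $X$, or whether it is homeomorphic to $X$. Moreover, no algorithm decides whether a finite $5$-dimensional simplicial complex is a PL manifold, or whether it is a topological manifold.
\end{corollary}

\begin{proof}
If $w=1$, then some $X\#X_w^i$ is diffeomorphic to $X$. If $w\neq1$, Grushko's theorem shows that every $\pi_1(X\#X_w^i)$ has larger rank than $\pi_1(X)$. This proves the first statement. For the second, the suspension of $X_w^i$ is a PL manifold when $X_w^i\cong S^4$, and is not a topological manifold when $\pi_1(X_w^i)\neq1$.
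\end{proof}

In the last theorem, a $2$-knot is given as a locally flat subcomplex of a triangulation of the standard $S^4$.

\begin{theorem}\label{thm:unknot}
No algorithm decides whether a $2$-knot in $S^4$ is unknotted, in either the smooth or the topological sense.
\end{theorem}

\begin{proof}
Perform surgery on $W$ along disjoint loops representing $\rho_1$ and $\xi$. Killing $\xi$ sends $\rho_1$ to $m$, whatever $w$ may be. So, as in the proof of Lemma \ref{lem:fuse}, at least one of the four choices of framing gives $S^4$. Find such a choice by searching through Pachner moves on the four manifolds in parallel. Let $K_w\subset S^4$ be the belt sphere of the surgery on $\xi$. Its group is $\pi_1(W)/\nc{\rho_1}$.

If $w\neq1$, this group contains $\Pi$ by Lemma \ref{lem:sc}, so it is not cyclic and $K_w$ is knotted in both senses. If $w=1$, the two loops are isotopic to a loop in the summand $M$ and the loop $S^1\times\{\mathrm{pt}\}$ in the other summand. Then $K_w$ bounds a smooth $3$-ball, namely a punctured $\{\mathrm{pt}\}\times S^3$, and so it is unknotted.
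\end{proof}

We have made no attempt to keep $k$ small, and there is a wide gap between Theorem \ref{thm:main} and the classifications in \cite{Meier-Zupan}, \cite{Schirmer} and \cite{MSZ}. Our manifolds are not built as boundaries of thickened $2$-complexes, so we also make no claim about the triviality problem for balanced group presentations.

Finally, the proof separates $S^4$ from the other $X_w^i$ by means of the fundamental group. It says nothing about tripods that are known in advance to be simply connected, such as the $(g,k_1,k_2,0)$-tripods of \cite{Schirmer}.

\begin{question}
Is there an algorithm which decides whether a $(k_1+k_2,k_1,k_2,0)$-trisection diagram describes the standard smooth $S^4$?
\end{question}

\section{Acknowledgements}

Several ingredients are borrowed. Attaching a knot group along a torsion element of a twist-spun knot group is the device Gonz\'alez-Acu\~na and Montesinos used to find $2$-knot groups with infinitely many ends \cite{GM}. The use of coprime torsion to make one relator do the work of several is familiar from the study of deficiency, for example in \cite{HLM}. The subgroup $\Delta$ is Mihailova's fiber product \cite{Mihailova}. Lemma \ref{lem:sc} and Proposition \ref{prop:four} follow the pattern of the Adian--Rabin theorem and of Markov's argument.

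\end{document}
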